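\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dom}{Dom}

\title{Power-law divergence of the steady-state conductivity\\
of anharmonic chains with momentum exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an unpinned chain of $N$ oscillators with a general nearest-neighbour potential, random exchanges of neighbouring momenta, and a Maxwellian or Langevin thermostat at each end. We prove that its heat conductivity, defined by the linear response of the steady current, lies between constant multiples of $N^{1/11}$ and $N^{3/4}$. Fourier's law thus fails by a power of the length. The result covers the Fermi--Pasta--Ulam and Toda potentials and requires no smallness of the anharmonicity. The proof adapts the $L^2$-hypocoercivity method for kinetic equations in bounded domains to the phase space of the chain, and combines it with the absorption of sound waves by the thermostats.
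\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The problem}

We study how the heat conductivity of an anharmonic chain depends on its length. The chain has $N\ge2$ particles of unit mass with momenta $p_1,\dots,p_N$. They are linked by springs with elongations $r_1,\dots,r_{N-1}$ and potential $V$, and a constant pressure $P$ acts on both ends. We set $U(r):=V(r)+Pr$, $\sigma_x:=U'(r_x)$ and $\sigma_0=\sigma_N:=0$. The dynamics is the Markov process with generator
\begin{equation}\label{eq:gen}
L_\eps:=A+\gamma\sum_{x=1}^{N-1}(\tau_x-1)
+\Gamma\big(Q_1^{1+\eps/2}-1\big)+\Gamma\big(Q_N^{1-\eps/2}-1\big).
\end{equation}
Here $\tau_x$ exchanges $p_x$ and $p_{x+1}$, the operators $Q$ are described below, and
\[
A:=\sum_{x=1}^{N-1}(p_{x+1}-p_x)\partial_{r_x}+\sum_{x=1}^N(\sigma_x-\sigma_{x-1})\partial_{p_x}
\]
is the Liouville operator of $H:=\sum p_x^2/2+\sum U(r_x)$. We fix $\Gamma,\gamma_0>0$ and let $0<\gamma\le\gamma_0$.

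\smallskip\noindent{\it Motivation.}
According to Fourier's law, a temperature difference $\eps$ drives a steady flux $\kappa_N\eps/N$, where $\kappa_N$ has a finite limit as $N\to\infty$. Deciding this from a microscopic model is a classical problem \cite{BLR}. For unpinned chains, simulations indicate instead that $\kappa_N$ grows like a power of $N$ \cite{LLP,LLP26}. Nonlinear fluctuating hydrodynamics predicts the exponent $1/3$ in general, and $1/2$ for an even potential at zero pressure \cite{vB,Spohn}. Following Basile, Bernardin and Olla \cite{BBO}, one adds to the Hamiltonian flow a noise that conserves momentum and energy, such as the exchanges in \eqref{eq:gen}. The power law is still observed \cite{BDLLOP,ILOS}. Our aim is to prove that $\kappa_N$ does grow at least like a power of $N$.

\smallskip\noindent{\it The thermostats.}
The operator $Q_x^T$ averages over $p_x$ with respect to the centred Gaussian law of variance $T$. Each end particle thus receives a fresh Maxwellian momentum at rate $\Gamma$, as at a diffusive wall in kinetic theory. Taking the mean temperature equal to $1$ is no restriction, since a change of units replaces $U$ by $U/T$. Langevin thermostats are treated in Section~\ref{sec:langevin}.

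\smallskip\noindent{\it The potential.}
We assume that $U$ is smooth and satisfies:
\begin{itemize}
\item[(A1)] $\liminf_{|r|\to\infty}\operatorname{sign}(r)\,U'(r)>0$.
\item[(A2)] $U''\ge-C$ and $|U'|+|U''|\le C(1+|U|)^n$ for some $C,n\ge0$.
\end{itemize}
Examples are all polynomials of positive even degree with positive leading coefficient, convex or not, and the Toda potential $V(r)=e^{-r}$ with $P>0$.

\subsection{Conservation laws}

For $\eps=0$ the product probability measure $\mu\propto e^{-H}$ is invariant. We write $\la\cdot\ra$ for its expectation, $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$, and $\|\cdot\|_q$ for the norm of $L^q(\mu)$. The centred functions form the subspace $L^2_0$.

By \emph{site} $x$ we mean the pair $(r_x,p_x)$, and $\varphi_x$ stands for a one-site function $\varphi(r,p)$ evaluated there. We use throughout the convention that \emph{a centred function of a variable that does not exist is zero}. Thus, with
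\[
\bar r:=r-\la r\ra,\qquad e:=U(r)-\la U\ra+\tfrac12(p^2-1),
\]
we have $p_0=p_{N+1}=0$, $\bar r_N=0$ and $e_N=\frac12(p_N^2-1)$. The local conservation laws are
\begin{equation}\label{eq:cons}
A\bar r_x=(p_{x+1}-p_x)\mathbf 1_{x<N},\qquad Ap_x=\sigma_x-\sigma_{x-1},\qquad Ae_x=j_{x-1}-j_x,
\end{equation}
where $j_x:=-\sigma_xp_{x+1}$. The exchanges add $\frac\gamma2(p_x^2-p_{x+1}^2)$ to the energy current $j_x$. Setting
\[
J:=\sum_{x=1}^{N-1}j_x,\qquad \delta:=p_1^2-p_N^2,\qquad J^\pm:=J\pm\frac\gamma2\,\delta,
\]
the total energy current is $J^+$. In a stationary state, its mean is $N-1$ times the flux through any bond.

Let $s:=a\bar r+be$ be the orthogonal projection of the one-site function $\sigma=U'(r)$ on the span of $\bar r$ and $e$, and let $\hat\sigma:=\sigma-s$. Integration by parts gives $\la\sigma\bar r\ra=1$ and $\la\sigma e\ra=0$. Hence $s\ne0$ and $a=\la\sigma s\ra=\la s^2\ra>0$. The number $c:=\sqrt a$ is the speed of sound.

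\subsection{Main results}

The notation $X\lesssim Y$ means $X\le CY$, where $C$ may depend on $U$, $\Gamma$, $\gamma_0$, on Lebesgue exponents and on fixed auxiliary functions. It never depends on $N$, on $\gamma$, or on the scales $\ell$ and $M$ introduced later. We write $L:=L_0$.

Our first result is a hypocoercivity estimate, which also provides the steady state.

\begin{theo}\label{theo:hypo}
The operator $L$ is invertible on $L^2_0$, and $\|L^{-1}\|\lesssim\gamma^{-1}N^2$. For $|\eps|$ small enough, depending on $N$ and $\gamma$, there is exactly one stationary probability measure $f_\eps\mu$ with $f_\eps\in L^2(\mu)$. The map $\eps\mapsto f_\eps\in L^2(\mu)$ is differentiable at $0$.
\end{theo}

We can therefore define the conductivity by
\[
\kappa_N:=\frac{d}{d\eps}\Big|_{\eps=0}\la f_\eps,J^+\ra .
\]

\begin{theo}\label{theo:main}
Assume (A1) and (A2). There is $N_0$, depending only on $U$, $\Gamma$ and $\gamma_0$, such that for all $N\ge N_0$ and $0<\gamma\le\gamma_0$,
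\[
\gamma\,N^{1/11}\lesssim\kappa_N\lesssim\gamma^{-1}N^{3/4}.
\]
\end{theo}

To our knowledge, the published literature contains no power-law lower bound on $\kappa_N$ for this model with a non-quadratic potential. We stress three features of the result.

\smallskip
-- It concerns the steady state of the open chain, which is the setting of most simulations.

\smallskip
-- The potential is not assumed to be convex, even, integrable or close to harmonic.

\smallskip
-- The noise acts on the momenta only, and it may vanish in the limit. The conductivity still diverges if $\gamma=\gamma_N\to0$ with $\gamma_NN^{1/11}\to\infty$.

\smallskip\noindent
We do not reach the predicted exponents. The case $\gamma=0$ and the case of a fixed temperature difference are also left open.

\medskip
Our starting point is the method of Bernou, Carrapatoso, Mischler and Tristani \cite{BCMT}, which builds on work of Guo \cite{Guo} and of Dolbeault, Mouhot and Schmeiser \cite{DMS}. In a kinetic equation, collisions control only the microscopic part of the solution. The macroscopic part is recovered by testing the equation against a velocity moment multiplied by $\nabla\Delta^{-1}$ of that part. An $H^2$ estimate bounds the error terms, and the test function is arranged so that the dissipation at the wall absorbs its boundary terms. In the chain, the exchanges play the role of collisions, and they see no function of the elongations. We use the same mechanism, in the resolvent form familiar from \cite{BFLS}, with the following changes.

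\smallskip
(i) The elliptic problem is posed on the space of elongations, and its $H^2$ estimate must be independent of the dimension. The velocity moment is replaced by the total momentum to the right of a spring. This gives a local inequality, Proposition~\ref{prop:local}, which is stronger than Theorem~\ref{theo:hypo}.

\smallskip
(ii) A one-dimensional version of the same corrector splits the nonlinear part $\hat\sigma$ of the force into controlled terms and a remainder that is quadratic in fields of large wavelength.

\smallskip
(iii) Estimating that remainder by (i) alone gives no divergence. We transport it along the characteristics of the linearized Euler equations until one of its factors has left the chain. The boundary terms created on the way are absorbed by the thermostats.

\medskip
Let us describe the closest earlier results. For harmonic interactions, the Green--Kubo integral was shown to diverge in \cite{BBO}, and the energy follows a fractional heat equation \cite{JKO}. The steady state of the harmonic chain with exchanges is analysed in \cite{LMP}, where the exponent $1/2$ is found. For anharmonic interactions, \cite{BBO} gives diverging upper bounds on the Green--Kubo integral and leaves lower bounds open. Bernardin and Gon\c calves \cite{BG} proved a lower bound $\lambda^{-1/4}$ on the Laplace transform of the current correlation, for a related model with two conservation laws and exponential interactions. Their proof uses explicit orthogonal polynomials, and the extension to other potentials is listed as an open problem in \cite{Bernardin}. These anharmonic results concern chains without thermostats. As noted in \cite{BG}, the usual passage from the Green--Kubo exponent to the steady-state exponent is not proved.

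We also borrow two ideas from other works. Testing against quadratic functions of the conserved fields goes back to Landim, Quastel, Salmhofer and Yau \cite{LQSY}; see Doyon \cite{Doyon} for a general formulation under clustering assumptions. The splitting in (ii) is a form of the second-order Boltzmann--Gibbs principle of Gon\c calves and Jara \cite{GJ}.

Section~\ref{sec:elliptic} collects the elliptic estimates. Theorems~\ref{theo:hypo} and~\ref{theo:main} are proved in Sections~\ref{sec:hypo} and~\ref{sec:main}, and Section~\ref{sec:langevin} extends them to Langevin thermostats.

\section{Elliptic equations}\label{sec:elliptic}

\subsection{The equation in one variable}

Let $\TT$ be the space of smooth functions $\varphi(r)$ such that $|\varphi|+|\varphi'|$ is bounded by a polynomial in $|U|$. By (A1) and (A2), it contains $r$, $U$ and $U'$, and its elements have moments of all orders. The following is the classical Stein equation for the measure $e^{-U}dr$.

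\begin{lem}\label{lem:stein}
For every centred $\varphi\in\TT$ there is $\chi$ with $\chi,\chi'\in\TT$ and $\chi'-U'\chi=\varphi$. It satisfies
\begin{equation}\label{eq:stein}
\la\chi\ra=-\la\varphi r\ra,\qquad \la\chi'\ra=-\la\varphi U\ra .
\end{equation}
\end{lem}

\begin{proof}
Take $\chi(r):=e^{U(r)}\int_{-\infty}^r\varphi e^{-U}=-e^{U(r)}\int_r^\infty\varphi e^{-U}$. For large $r>0$, (A1) allows the change of variable $u=U(r')$, and for some $n$,
\[
|\chi(r)|\lesssim\int_{U(r)}^\infty(1+u)^ne^{U(r)-u}\,du\lesssim(1+U(r))^n .
\]
The case $r<0$ is symmetric. The equation and (A2) then bound $\chi'$ and $\chi''$. Integration by parts gives $\la\varphi g\ra=-\la\chi g'\ra$ for $g\in\TT$. Choosing $g=r$, $g=U$ and $g=1$ yields \eqref{eq:stein}.
\end{proof}

\subsection{An $H^2$ estimate independent of the dimension}

Let $I\subset\{1,\dots,N-1\}$. For a function $u$ of $(r_x)_{x\in I}$ we write $u_x:=\partial_{r_x}u$ and
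\[
\HH u:=\sum_{x\in I}(-u_{xx}+\sigma_xu_x).
\]

\begin{lem}\label{lem:H2}
The space $\HH\,C_c^\infty(\R^I)$ is dense in the centred $L^2$ functions of $(r_x)_{x\in I}$. For $u\in C_c^\infty(\R^I)$, uniformly in $I$,
\[
\sum_x\|u_x\|^2+\sum_{x,z}\|u_{xz}\|^2\lesssim\|\HH u\|^2 .
\]
\end{lem}

\begin{proof}
We use three standard facts, for which we refer to \cite{BGL}. Under (A1), the measure $e^{-U}dr$ satisfies a Poincar\'e inequality, by Muckenhoupt's criterion. This inequality passes to products with the same constant. The operator $\HH$ is essentially self-adjoint on $C_c^\infty$.

Hence $\HH$ has a spectral gap that is uniform in $I$. This gives the density statement and the bound $\sum\|u_x\|^2=\la u,\HH u\ra\lesssim\|\HH u\|^2$. The second derivatives are controlled by $U''\ge-C$ and Bochner's identity
\[
\|\HH u\|^2=\sum_{x,z}\|u_{xz}\|^2+\sum_x\la U''(r_x)u_x^2\ra. \qedhere
\]
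\end{proof}

\section{Proof of Theorem~\ref{theo:hypo}}\label{sec:hypo}

The level sets of $H$ are compact, so the Hamiltonian flow is global. Its generator $A$ is skew-adjoint on $L^2(\mu)$, and $\Dom(A)$ contains every smooth $B$ with $B,AB\in L^2(\mu)$.

Write $Q_x:=Q_x^1$ and introduce the orthogonal projections
\[
D_0:=1-Q_1,\qquad D_z:=\tfrac12(1-\tau_z)\quad(1\le z\le N-1),\qquad D_N:=1-Q_N .
\]
Then $L=A+S$ and $L^*=-A+S$, where $S:=-2\gamma\sum_{z=1}^{N-1}D_z-\Gamma(D_0+D_N)$ is bounded. We set
\[
\DD(f,g):=-\la f,Sg\ra,\qquad \DD(f):=\DD(f,f),\qquad \EE(f):=\sum_{z=0}^N\|D_zf\|^2 ,
\]
so that $\gamma\,\EE\lesssim\DD\lesssim\EE$. For $f,B\in\Dom(A)$,
\begin{equation}\label{eq:weak}
\la f,AB\ra=\la L^*f,B\ra+\DD(f,B).
\end{equation}
The goal of the next two subsections is the following inequality.

\begin{prop}\label{prop:local}
Let $\Phi\in L^2_0$ depend on at most $n$ sites. For every $f\in\Dom(A)$,
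\[
|\la f,\Phi\ra|\lesssim\sqrt{Nn}\,\big(\EE(f)^{1/2}+\|L^*f\|\big)\,\|\Phi\| .
\]
\end{prop}

\subsection{Microscopic part}

For a set $I$ of sites, let $Q_I:=\prod_{x\in I}Q_x$.

\begin{lem}\label{lem:micro}
We have $\|f-Q_If\|^2\lesssim N|I|\,\EE(f)$.
\end{lem}

\begin{proof}
The transposition $\pi$ of $p_x$ and $p_N$ is a product of exchanges $\tau_z$, each used at most twice. Hence $\|\pi f-f\|\le4\sum_z\|D_zf\|$. Since $Q_x=\pi Q_N\pi$,
\[
\|f-Q_xf\|=\|D_N\pi f\|\le\|D_Nf\|+\|\pi f-f\|\lesssim\sqrt{N\EE(f)} .
\]
The $Q_x$ are commuting orthogonal projections, so $1-Q_I\le\sum_{x\in I}(1-Q_x)$.
\end{proof}

\subsection{Macroscopic part}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $I$ be the set of sites on which $\Phi$ depends. Lemma~\ref{lem:micro} bounds $\la f,\Phi-Q_I\Phi\ra$. The function $Q_I\Phi$ is centred and depends only on the elongations in $I$. By Lemma~\ref{lem:H2}, it suffices to treat $\Phi=\HH u$ with $u\in C_c^\infty(\R^I)$ and $N\notin I$.

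We introduce the corrector
\[
B:=\sum_{x\in I}P_xu_x,\qquad P_x:=\sum_{y>x}p_y .
\]
We have $AP_x=-\sigma_x$, and $D_zP_x=\frac12(p_{z+1}-p_z)\mathbf 1_{x=z}$ for $1\le z\le N-1$. Therefore
\[
AB=-\HH u+\sum_{z\in I}\eta_z+\Theta,
\]
where
\[
\eta_z:=(p_{z+1}-p_z)\,(1-D_z)\sum_{x\in I}P_xu_{xz},\qquad
\Theta:=\sum_{z\in I}\big(\tfrac12(p_{z+1}-p_z)^2-1\big)u_{zz}.
\]

The function $\eta_z$ belongs to $\Ran D_z$ and its two factors are independent. Since $\|P_x\|^2\le N$, we get $\|\eta_z\|^2\le2Nn\sum_x\|u_{xz}\|^2$. By Lemma~\ref{lem:H2},
\[
\Big|\sum_z\la f,\eta_z\ra\Big|\lesssim\sqrt{Nn}\,\EE(f)^{1/2}\|\HH u\| .
\]

The terms of $\Theta$ are orthogonal when their indices differ by at least $2$, so $\|\Theta\|\lesssim\|\HH u\|$. Moreover $Q_{I\cup(I+1)}\Theta=0$. By Lemma~\ref{lem:micro}, $\la f,\Theta\ra$ obeys the same bound.

Finally, $\|B\|^2\le Nn\sum\|u_x\|^2$. We also have $D_0B=0$ and $D_NB=p_N\sum u_x$, so that $\EE(B)\lesssim n\sum\|u_x\|^2$. We conclude by estimating $\la f,AB\ra$ with \eqref{eq:weak} and Lemma~\ref{lem:H2}.
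\end{proof}

\subsection{The steady state}

\begin{proof}[Proof of Theorem~\ref{theo:hypo}]
Let $f\in\Dom(A)\cap L^2_0$. Apply Proposition~\ref{prop:local} with $\Phi=f$ and $n=N$, and use $\gamma\EE(f)\lesssim\DD(f)\le\|f\|\|L^*f\|$. This gives $\|f\|\lesssim\gamma^{-1}N^2\|L^*f\|$. Reversing all momenta exchanges $L$ and $L^*$, so the same bound holds for $L$. Both operators are therefore invertible on $L^2_0$.

Let $m_T$ be the density of the centred Gaussian law of variance $T$ with respect to the standard one. Then $m_T=1+\frac12(T-1)(p^2-1)+O((T-1)^2)$ in $L^2$. Densities with respect to $\mu$ evolve under $L_\eps^*=L^*+R_\eps$, where
\[
R_\eps f:=\Gamma\big(m_{1+\eps/2}(p_1)-1\big)Q_1f+\Gamma\big(m_{1-\eps/2}(p_N)-1\big)Q_Nf .
\]
This operator maps $L^2(\mu)$ into $L^2_0$ with norm $O(\eps)$, and $R_\eps1=\eps\Gamma\delta/4+O(\eps^2)$. For small $\eps$, the operator $L^*_\eps$ is thus invertible on $L^2_0$. Its kernel is spanned by a function
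\begin{equation}\label{eq:h}
f_\eps=1+\eps f'+O(\eps^2),\qquad \la f_\eps\ra=1,\qquad -L^*f'=\tfrac\Gamma4\,\delta .
\end{equation}
The semigroup generated by $L^*_\eps$ preserves positivity and mass. It maps $|f_\eps|$ to a function that is at least $|f_\eps|$ and has the same integral. Hence $|f_\eps|$ is also in the kernel, and $f_\eps\ge0$.
\end{proof}

\section{Proof of Theorem~\ref{theo:main}}\label{sec:main}

In this section $N$ is large, $\ell$ is an integer with $2\le\ell\le N/100$, and $q\ge2$ is any fixed exponent. We shall often use three elementary facts.

\smallskip
(O1) Products of centred one-site functions at distinct sites are orthogonal unless they involve the same set of sites. For a bounded number of factors with bounded norms, and a kernel $k$ vanishing when two indices coincide, this gives
$\|\sum k(x_1,\dots,x_d)\varphi^1_{x_1}\cdots\varphi^d_{x_d}\|^2\lesssim\sum k^2$.

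\smallskip
(O2) If $X_x$ is a centred function of site $x$ times a function of the sites to its right, then $\|\sum X_x\|_q^2\lesssim\sum\|X_x\|_q^2$. This is Burkholder's inequality.

\smallskip
(O3) $\|D_z(fg)\|_q\lesssim\|D_zf\|_{2q}\|g\|_{2q}+\|f\|_{2q}\|D_zg\|_{2q}$. Indeed, $\|D_zf\|_q$ is comparable to the $L^q$ norm of the change of $f$ under the corresponding exchange or resampling.

\subsection{Linear response}

Let $w\in L^2_0$ be the solution of $-L^*w=J^-$.

\begin{lem}\label{lem:response}
We have $(N-1)(\kappa_N-\gamma/2)=\DD(w)+\gamma\la w,\delta\ra$, and $|\la w,\delta\ra|\lesssim\DD(w)^{1/2}$.
\end{lem}

\begin{proof}
Let $X:=\sum_x\big(\frac12-\frac{x-1}{N-1}\big)e_x$. A direct computation using \eqref{eq:cons} gives
\[
AX=-\frac J{N-1},\qquad SX=-\frac{\gamma\,\delta}{2(N-1)}-\frac\Gamma4\,\delta .
\]
Comparing with \eqref{eq:h}, we find $f'=X+w/(N-1)$. Now $\kappa_N=\la f',J^+\ra$, while $\la X,J^+\ra=\gamma/2$ and $\la w,J^-\ra=\DD(w)$. This proves the identity. The bound follows from $p_1^2-1\in\Ran D_0$ and $p_N^2-1\in\Ran D_N$.
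\end{proof}

It remains to estimate $\DD(w)$. We introduce a seminorm on $L^2(\mu)$ by
\[
[\Phi]:=\frac{|\la w,\Phi\ra|}{\Lambda},\qquad \Lambda:=\EE(w)^{1/2}+N^{1/2}.
\]
Since $\|J^-\|\lesssim\sqrt N$, Proposition~\ref{prop:local}, the Cauchy--Schwarz inequality and \eqref{eq:weak} give the following rules.

\smallskip
(R1) If $\Phi$ depends on at most $n$ sites, then $[\Phi]\lesssim\sqrt{Nn}\,\|\Phi\|$.

\smallskip
(R2) If $\eta_z\in\Ran D_z$ for each $z$, then $[\sum\eta_z]\le(\sum\|\eta_z\|^2)^{1/2}$.

\smallskip
(R3) $[AB]\lesssim\EE(B)^{1/2}+N^{-1/2}|\la J^-,B\ra|\lesssim\EE(B)^{1/2}+\|B\|$.

\smallskip
(R4) If $\eta_z\in\Ran D_z$, and if $W$ and each $\eta_z$ depend on $O(\ell)$ sites, then
\[
\Big[W\sum_z\eta_z\Big]\lesssim\Big(\sum_z\|W\eta_z\|^2\Big)^{1/2}+\sqrt{N\ell}\,\sum_z\|\eta_zD_zW\| .
\]
To see (R4), note that $\eta_z(1-D_z)W\in\Ran D_z$. Hence $W\eta_z=D_z(W\eta_z)+(1-D_z)(\eta_zD_zW)$, and we apply (R2) to the first term and (R1) to the second.

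\subsection{Fast observables}

We call \emph{slow} the linear combinations of $\bar r$, $p$ and $e$. We call \emph{fast} the observables $\psi_x$ of the following three types, where $\varphi\in\TT$ is centred:
\begin{itemize}
\item[(F1)] $\psi_x=\varphi(r_x)+\beta(p_x^2-1)$, with $\psi$ orthogonal to $\bar r$ and $e$;
\item[(F2)] $\psi_x=\varphi(r_x)p_x$;
\item[(F3)] $\psi_x=j_x$.
\end{itemize}
For instance, $\hat\sigma$ is of type (F1).

A \emph{weight} is a nonincreasing sequence $(\omega_m)_{m\ge1}$ with $\omega_1=1$ and $\omega_m=0$ for $m>21\ell$, such that $\rho_m:=\omega_m-\omega_{m+1}\lesssim1/\ell$. We set $\Pi_x:=\sum_{m\ge1}\omega_mp_{x+m}$.

\begin{lem}\label{lem:split}
Let $\psi$ be fast. There are a centred $\chi\in\TT$ and at most two pairs $(\phi,h)$, with $\phi$ a centred one-site function and $h\in\{p,p^2-1\}$, such that for every weight and $1\le x\le N-1$,
\begin{equation}\label{eq:split}
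\psi_x=A(\chi_x\Pi_x)+\sum_{z=x}^N\eta_{x,z}+\varrho_x .
\end{equation}
Here $\eta_{x,z}\in\Ran D_z$. The term $\eta_{x,x}$ depends on the sites in $[x,x+21\ell]$ and satisfies $\|\eta_{x,x}\|_q\lesssim\sqrt\ell$. The other terms are
\begin{gather*}
\eta_{x,z}=\omega_{z-x}\sum_{(\phi,h)}\phi_x\,(h_z-h_{z+1})\qquad(z>x),\\
\varrho_x=\sum_{m\ge1}\rho_m\Big(\sum_{(\phi,h)}\phi_xh_{x+m+1}-\chi_x\sigma_{x+m}\Big).
\end{gather*}
In each pair, either $\phi\in\TT$, or $(\phi,h)=(\chi'(r)p,\,p)$.
\end{lem}

\begin{proof}
We have the telescopic identity
\[
h_{x+1}=\sum_{m\ge1}\omega_m(h_{x+m}-h_{x+m+1})+\sum_{m\ge1}\rho_mh_{x+m+1},
\]
and $h_z-h_{z+1}\in\Ran D_z$ for $1\le z\le N$. For $z=N$, this is where the thermostat is used. It is therefore enough to write
\begin{equation}\label{eq:split0}
\psi_x=A(\chi_x\Pi_x)+\eta_{x,x}+\sum_{(\phi,h)}\phi_xh_{x+1}-\chi_x\sum_m\rho_m\sigma_{x+m}.
\end{equation}
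For (F3), take $\chi=0$, $\eta_{x,x}=0$ and the pair $(-\sigma,p)$. For (F2), take $\chi=0$, $\eta_{x,x}=\varphi(r_x)(p_x-p_{x+1})$ and the pair $(\varphi,p)$.

For (F1), let $\chi$ be given by Lemma~\ref{lem:stein}. The orthogonality conditions read $\la\varphi r\ra=0$ and $\la\varphi U\ra+\beta=0$. By \eqref{eq:stein}, both $\chi$ and $\zeta:=\chi'-\beta$ are centred. Write $\Pi_x=p_{x+1}+\Pi_x'$. Since $A\Pi_x=-\sigma_x+\sum\rho_m\sigma_{x+m}$ and $\chi'-\sigma\chi=\varphi$,
\[
A(\chi_x\Pi_x)=\varphi_x+\chi'_x(p_{x+1}^2-1)-\chi'_xp_xp_{x+1}
+\chi'_x(p_{x+1}-p_x)\Pi'_x+\chi_x\sum_m\rho_m\sigma_{x+m}.
\]
The first two terms on the right add up to $\psi_x+\beta(p_{x+1}^2-p_x^2)+\zeta_x(p_{x+1}^2-1)$. Thus \eqref{eq:split0} holds with the pairs $(-\zeta,p^2-1)$ and $(\chi'p,p)$, and with
\[
\eta_{x,x}:=-\beta(p_{x+1}^2-p_x^2)-\chi'_x(p_{x+1}-p_x)\Pi'_x .
\]
This function is odd under $\tau_x$, and its norm is bounded by (O2).
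\end{proof}

\subsection{Fluctuation fields}

A \emph{profile} is a function $g(x)=\ell^{-1/2}\theta(x/\ell)$, where $\|\theta\|_{C^2}\le1$ and $\theta$ is supported in an interval of length $4$. Several functions are \emph{separated} if they are supported in intervals of length $4\ell$ that meet $[1,N]$ and lie at mutual distance at least $10\ell$. We set
\[
Y(g,\varphi):=\sum_{x=1}^Ng(x)\varphi_x .
\]
For a profile $g$ and the centred observables considered here, (O2) gives $\|Y(g,\varphi)\|_q\lesssim1$. If $g$ is a profile and $\varphi$ is slow, we call $Y$ a \emph{slow field}. An exchange then modifies $Y$ by $O(\ell^{-3/2})$ and a resampling by $O(\ell^{-1/2})$, whence
\begin{equation}\label{eq:DY}
\sum_{z=0}^N\|D_zY\|_q\lesssim\ell^{-1/2}.
\end{equation}

A basis of the slow observables is formed by the two sound modes and the heat mode, which we label by their velocities:
\[
\xi^{\pm c}:=p\mp s/c,\qquad \xi^0:=e .
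\]
Summation by parts in \eqref{eq:cons} gives, up to errors $O(\ell^{-2})$ in $L^q$,
\begin{gather*}
AY(g,p)=-Y(g',s)-Y(g',\hat\sigma),\qquad AY(g,e)=Y(g',j),\\
AY(g,\bar r)=-Y(g',p)+g(N)p_N-g(0)p_1 .
\end{gather*}
Since $a=c^2$, it follows that for $v\in\{-c,0,c\}$,
\begin{equation}\label{eq:euler}
AY(g,\xi^v)=v\,Y(g',\xi^v)+Y(g',\psi^v)-v\big(g(N)p_N-g(0)p_1\big)+E .
\end{equation}
Here $\|E\|_q\lesssim\ell^{-2}$, $\psi^0:=j$ and $\psi^{\pm c}:=-\hat\sigma\mp(b/c)j$.

Rule (R1) bounds a product of three fields by $\sqrt{N\ell}$. The next lemma gains a factor $\sqrt\ell$ when one of them is fast.

\begin{lem}\label{lem:replace}
Let $\psi$ be fast, and let $g$ be supported in an interval of length $4\ell$, with $|g|\le\ell^{-1/2}$. Let $Y_1$ be a slow field with profile $g_1$. Assume one of the following:
\begin{itemize}
\item[(a)] $Y_2$ is a slow field;
\item[(b)] $Y_2=Y(g_2,\varphi)$ for a profile $g_2$ and a centred $\varphi\in\TT$, and $g,g_1,g_2$ are separated.
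\end{itemize}
Then $[Y_1Y_2\,Y(g,\psi)]\lesssim\sqrt N$.
\end{lem}

\begin{proof}
All functions in this proof depend on $O(\ell)$ sites. Put $Z:=Y_1Y_2$. In both cases, \eqref{eq:DY} and (O3) give $\sum_z\|D_zZ\|_q\lesssim\ell^{-1/2}$. Apply \eqref{eq:split} with the weight $\omega_m=(1-(m-1)/\ell)_+$. We obtain
\[
Y(g,\psi)=AB+\sum_z\eta_z+\varrho,\qquad B:=\sum_{x<N}g(x)\chi_x\Pi_x ,
\]
where $\eta_z:=\sum_xg(x)\eta_{x,z}$ and $\varrho:=\sum_{x<N}g(x)\varrho_x+g(N)\psi_N$. Only $O(\ell)$ of the $\eta_z$ and of the $D_zB$ are nonzero. By (O2),
\[
\|B\|_q\lesssim\ell^{1/2},\qquad \|D_zB\|_q+\|\eta_z\|_q\lesssim1,\qquad \|\varrho\|_q\lesssim\ell^{-1/2}.
\]
Rule (R1) gives $[Z\varrho]\lesssim\sqrt N$, and (R4) gives $[Z\sum\eta_z]\lesssim\sqrt\ell+\sqrt N$.

It remains to treat
\[
Z\,AB=A(ZB)-(AY_1)Y_2B-(AY_2)Y_1B .
\]
By (O3) we have $\EE(ZB)+\|ZB\|^2\lesssim\ell$, so (R3) gives $[A(ZB)]\lesssim\sqrt\ell$.

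By \eqref{eq:euler}, $AY_1$ is the sum of a function of size $O(1/\ell)$ in $L^q$ and of multiples $O(\ell^{-1/2})$ of $p_1$ and $p_N$. The first part contributes $O(\sqrt N)$ by (R1). For the boundary part we use (R4) with $W=Y_2B$. Since $\|D_0W\|_q+\|D_NW\|_q\lesssim1$, it also contributes $O(\sqrt N)$.

In case (a), the term with $AY_2$ is handled in the same way. In case (b),
\[
AY_2=\sum_{x<N}g_2(x)\varphi'(r_x)(p_{x+1}-p_x).
\]
By separation, $Y_1B$ does not depend on the momenta in this sum. Hence (R2) gives $[(AY_2)Y_1B]\lesssim\sqrt\ell$.
\end{proof}

\subsection{Sound waves and boundary terms}

We now use the fact that sound leaves the chain in a time of order $N$.

\begin{lem}\label{lem:escape}
Let $g_1,g_2,g_3$ be separated profiles, and let $v_i\in\{-c,0,c\}$ with $v_1\neq0$. Then
\[
\Big[\prod_{i=1}^3Y(g_i,\xi^{v_i})\Big]\lesssim\frac{N^{3/2}}\ell .
\]
\end{lem}

\begin{proof}
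Set $g_i^t:=g_i(\cdot-v_it)$, $Y_i^t:=Y(g_i^t,\xi^{v_i})$ and $B^t:=Y_1^tY_2^tY_3^t$. At time $t_0:=2N/c$ we have $Y_1^{t_0}=0$. Therefore
\[
B^0=\int_0^{t_0}\big(AB^t-(\partial_t+A)B^t\big)\,dt .
\]
Since $\ell^{-1/2}\le\sqrt N/\ell$, it suffices to bound the seminorm of the integrand by $O(\ell^{-1/2}+\sqrt N/\ell)$.

\smallskip\noindent{\sl Step 1. The term $AB^t$.}
By \eqref{eq:DY} and (O3), $\EE(B^t)\lesssim1/\ell$. Integration by parts gives $\la j_x,B^t\ra=-\la\partial_{r_x}\partial_{p_{x+1}}B^t\ra$. The two derivatives must fall on different fields, so this is $O(1/\ell)$. It vanishes for all but $O(\ell)$ values of $x$. Hence $|\la J^-,B^t\ra|\lesssim1$, and (R3) gives $[AB^t]\lesssim\ell^{-1/2}$.

\smallskip\noindent{\sl Step 2. Bulk terms.}
By \eqref{eq:euler},
\[
(\partial_t+A)Y_i^t=Y\big((g_i^t)',\psi^{v_i}\big)-v_i\big(g_i^t(N)p_N-g_i^t(0)p_1\big)+E .
\]
This has to be multiplied by the product $Z$ of the two other fields. The first term contributes $O(\sqrt N/\ell)$ by Lemma~\ref{lem:replace}(a). The last one contributes $O(\sqrt{N\ell}\,\ell^{-2})$ by (R1).

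\smallskip\noindent{\sl Step 3. Boundary terms.}
We claim that for $t\ge0$, the supports of two sound profiles cannot both meet $[N-1,N]$, nor both meet $[0,1]$. If the two velocities are equal, this follows from separation. If they are opposite, one of the profiles moves away from the end in question, towards the interior. Its initial supporting interval meets $[1,N]$ and has length $4\ell$, so it can touch that end only if $ct\le4\ell+1$. The two initial supports would then be at distance at most $8\ell+3<10\ell$, a contradiction.

Suppose now that $v_i\,g_i^t(N)\ne0$. By the claim, each factor of $Z$ is either independent of $p_N$ or a heat field, which is even in $p_N$. Thus $p_NZ\in\Ran D_N$, and (R2) gives $[g_i^t(N)p_NZ]\lesssim\ell^{-1/2}$. The left end is treated in the same way.
\end{proof}

\begin{cor}\label{cor:cubic}
Let $g_1,g_2,g_3$ be separated profiles and $\xi\in\{p,s\}$. Assume either that $\phi\in\TT$ is centred and $\phi'\in\{\sigma,p,p^2-1,j\}$, or that $\phi=\varphi(r)p$ with $\varphi\in\TT$ and $\phi'=p$. (Here $\phi'$ is a second observable, not a derivative.) Then
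\[
\big[Y(g_1,\xi)\,Y(g_2,\phi)\,Y(g_3,\phi')\big]\lesssim N^{3/2}/\ell .
\]
\end{cor}

\begin{proof}
Each of $\phi$ and $\phi'$ is the sum of a slow and a fast observable. We first remove the fast part of $\phi'$, if there is one, by Lemma~\ref{lem:replace}(b). We then remove the fast part of $\phi$ by Lemma~\ref{lem:replace}(a). Both errors are $O(\sqrt N)$. We expand what remains in the basis $(\xi^v)$ and apply Lemma~\ref{lem:escape}. This is allowed because $p$ and $s$ are combinations of $\xi^{c}$ and $\xi^{-c}$.
\end{proof}

\subsection{Quadratic fields}

Let $100\ell\le M\le N/10$. A smooth kernel $k$ on $\R^2$ is called \emph{admissible} if it vanishes unless $M/2\le|x-y|\le4M$, and if $|\partial^\alpha k|\lesssim_\alpha M^{-1-|\alpha|}$ on $[-N,2N]^2$ for every $\alpha$. The next estimate is the key to both bounds in Theorem~\ref{theo:main}.

\begin{prop}\label{prop:quad}
If $k$ is admissible, $\xi\in\{p,s\}$ and $\psi\in\{\hat\sigma,j\}$, then
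\[
\Big[\sum_{x,y=1}^Nk(x,y)\,\psi_x\,\xi_y\Big]\lesssim\Big(\frac{N\ell}M\Big)^{1/2}+\Big(\frac N\ell\Big)^{5/2}.
\]
\end{prop}

\begin{proof}
We use the weight $\omega_m=\omega(m/\ell)$, where $\omega$ is a fixed smooth nonincreasing function, equal to $1$ on $(-\infty,20]$ and to $0$ on $[21,\infty)$. Then $\rho_m$ is supported in $[20\ell-1,21\ell]$. Put
\[
Z_x:=\sum_yk(x,y)\xi_y,\qquad B:=\sum_{x<N}Z_x\chi_x\Pi_x .
\]
The function $Z_x$ depends only on sites at distance at least $50\ell$ from $x$, and $\|Z_x\|^2\lesssim1/M$. By \eqref{eq:split}, the sum to be estimated equals
\begin{equation}\label{eq:five}
Z_N\psi_N+\sum_z\sum_{x<N}Z_x\eta_{x,z}+AB-\sum_{x<N}(AZ_x)\chi_x\Pi_x+\sum_{x<N}Z_x\varrho_x .
\end{equation}

\smallskip\noindent{\sl Step 1. The first three terms.}
We have $Z_N\psi_N\in\Ran D_N$, with norm $O(M^{-1/2})$. For each $z$, the function $\sum_xZ_x\eta_{x,z}$ belongs to $\Ran D_z$, and by (O1) its squared norm is $O(\ell/M)$.

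The function $B$ is a combination of products of centred functions at three distinct sites. Hence $\la J^-,B\ra=0$. The squares of its coefficients sum to $O(N\ell/M)$, and each product is affected by a bounded number of the $D_z$. By (O1), $\EE(B)\lesssim N\ell/M$.

By (R2) and (R3), the first three terms of \eqref{eq:five} contribute $O((N\ell/M)^{1/2})$.

\smallskip\noindent{\sl Step 2. The fourth term.}
By \eqref{eq:cons} and summation by parts,
\[
AZ_x=a\,\mathbf 1_{\xi=s}\sum_{y<N}k(x,y)(p_{y+1}-p_y)+\sum_yk_1(x,y)\phi'_y .
\]
Here $\phi'=\sigma$ if $\xi=p$, and $\phi'=j$ if $\xi=s$. The kernel $k_1$ is a multiple of $k(x,y+1)-k(x,y)$, so that $|\partial^\alpha k_1|\lesssim_\alpha M^{-2-|\alpha|}$.

By (O1), $\|\sum_xk(x,y)\chi_x\Pi_x\|^2\lesssim\ell/M$, and this function does not depend on $p_y$ or $p_{y+1}$. By (R2), the first part of $AZ_x$ contributes $O((N\ell/M)^{1/2})$.

For the second part, put $\Omega:=\sum\omega_m\lesssim\ell$ and $\tilde\omega_m:=\sum_{i\le m}\omega_i-\Omega\sum_{i<m}\rho_i$. Then $|\tilde\omega_m|\lesssim\ell$, $\tilde\omega_m=0$ for $m>21\ell$, and
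\[
\Pi_x=\sum_{m\ge1}\tilde\omega_m(p_{x+m}-p_{x+m+1})+\Omega\sum_{m\ge1}\rho_mp_{x+m+1}.
\]
For each $z$, the first sum produces an element of $\Ran D_z$, whose squared norm is $O(\ell^3/M^3)$ by (O1). Its total contribution is again $O((N\ell/M)^{1/2})$. The second sum produces the cubic term
\begin{equation}\label{eq:cubic}
\sum_{x,y,z}\Omega\,k_1(x,y)\,\rho_{z-x-1}\;\phi'_y\,\chi_x\,p_z .
\end{equation}

\smallskip\noindent{\sl Step 3. Cubic terms.}
We are left with \eqref{eq:cubic} and $\sum Z_x\varrho_x$. Together they form a bounded number of sums
\[
\sum_{x,y,z=1}^N\tilde k(x,y,z)\,\varphi^1_x\varphi^2_y\varphi^3_z ,
\]
in which the three observables are, in some order, as in Corollary~\ref{cor:cubic}. The kernel satisfies $|\partial^\alpha\tilde k|\lesssim_\alpha(M\ell)^{-1}\ell^{-|\alpha|}$. It is supported where
\[
M/2-1\le|x-y|\le4M+1,\qquad 20\ell-1\le z-x\le21\ell+1 .
\]

Cut $\tilde k$ by a smooth partition of unity into pieces supported in cubes of side $2\ell$. There are $O(NM/\ell^2)$ nonzero pieces whose cube meets $[1,N]^3$. Expand each of them in a Fourier series on the concentric cube of side $4\ell$. Multiply the series by a smooth product cutoff, equal to $1$ on the smaller cube and supported in the larger one. The Fourier coefficients decay faster than any power, while the $C^2$ norms of the rescaled modes grow polynomially. Each piece is therefore a combination of products of three separated profiles, and the absolute values of its coefficients sum to $O((M\ell)^{-1}\ell^{3/2})$.

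By Corollary~\ref{cor:cubic}, the cubic terms contribute at most a constant times
\[
\frac{NM}{\ell^2}\cdot\frac{\ell^{3/2}}{M\ell}\cdot\frac{N^{3/2}}\ell=\Big(\frac N\ell\Big)^{5/2}. \qedhere
\]
\end{proof}

\subsection{The lower bound}

Take $M:=N^{10/11}$ and $\ell:=\lfloor N^{9/11}\rfloor$. Let $K(z):=K_0((z-\frac12)/M)$, where $K_0$ is smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Then $K_1(z):=K(z)-K(z+1)$ is odd. Our test function is the energy current of the sound waves of wavelength larger than $M$, up to normalization:
\[
F:=\sum_{x,y=1}^NK(x-y)\,p_xs_y .
\]

\smallskip\noindent{\sl Step 1. Overlap with the current.}
For $x<N$ we have $\la j_x,F\ra=-\la\partial_{r_x}\partial_{p_{x+1}}F\ra=-aK(1)=-a$. Moreover $\la\delta,F\ra=0$, since $F$ is odd in the momenta. Thus $\la J^-,F\ra=-a(N-1)$, and \eqref{eq:weak} gives
\begin{equation}\label{eq:test}
N\lesssim\Lambda\,\big(\EE(F)^{1/2}+[AF]\big).
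\end{equation}

\smallskip\noindent{\sl Step 2. Dissipation of $F$.}
Let $1\le z\le N-1$. In the coefficients of $F$, replace the index $z+1$ by $z$. The resulting function depends on $p_z$ and $p_{z+1}$ only through $p_z+p_{z+1}$ and $p_z^2+p_{z+1}^2$, so it is annihilated by $D_z$. We have changed $O(M)$ off-diagonal coefficients, each by $O(1/M)$. By (O1), $\|D_zF\|^2\lesssim1/M$.

Only $O(M)$ terms of $F$ involve $p_1$ or $p_N$, so $\|D_0F\|^2+\|D_NF\|^2\lesssim M$. Altogether $\EE(F)\lesssim N/M+M\lesssim N^{10/11}$.

\smallskip\noindent{\sl Step 3. The term $AF$.}
By \eqref{eq:cons} and summation by parts,
\begin{align*}
AF={}&\sum_{x,y}K_1(x-y)\,(\sigma_xs_y-a\,p_xp_y)+b\sum_{x,y}K_1(y-x-1)\,j_xp_y\\
&+a\,p_N\sum_xK(x-N)p_x-a\,p_1\sum_xK(x)p_x .
\end{align*}
Since $K_1$ is odd, the sums of $K_1(x-y)p_xp_y$ and of $K_1(x-y)s_xs_y$ vanish. The first line thus reduces to
\[
\sum_{x,y}K_1(x-y)\,\hat\sigma_xs_y+b\sum_{x,y}K_1(y-x-1)\,j_xp_y .
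\]
Both kernels are admissible. By Proposition~\ref{prop:quad}, this contributes $O(N^{5/11})$.

Since $K(0)=K(1)=1$, the two terms of the second line have opposite means. After centring, they belong to $\Ran D_N$ and $\Ran D_0$ respectively, and their norms are $O(\sqrt M)$. By (R2), we conclude that $[AF]\lesssim N^{5/11}$.

\smallskip\noindent{\sl Step 4. Conclusion.}
Now \eqref{eq:test} gives $\EE(w)^{1/2}+N^{1/2}\gtrsim N^{6/11}$. For large $N$, it follows that
\[
\DD(w)\gtrsim\gamma\,\EE(w)\gtrsim\gamma N^{12/11}.
\]
By Lemma~\ref{lem:response}, $(N-1)\kappa_N\ge\frac12\DD(w)-C\gamma^2$. Hence $\kappa_N\gtrsim\gamma N^{1/11}$ for $N\ge N_0$, with $N_0$ independent of $\gamma$. \qed

\subsection{The upper bound}

Take now $M:=N^{3/4}$ and $\ell:=\lfloor M/100\rfloor$, so that the bound of Proposition~\ref{prop:quad} is $O(N^{5/8})$. Let $K$ now be a smooth even function supported in $M\le|z|\le2M$, with $\sum_{z\in\mathbf Z}K(z)=1$ and $|K^{(n)}|\lesssim_nM^{-1-n}$.

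\smallskip\noindent{\sl Step 1. Smoothing the current.}
Since $K$ has total mass $1$, there is a bounded sequence $u$, supported in $[-3M,3M]$, such that
\[
p_{x+1}-\sum_yK(x+1-y)p_y=\sum_{z=0}^Nu(z-x)(p_z-p_{z+1}).
\]
We multiply by $\sigma_x$ and sum over $x$. As $\|\sum_xu(z-x)\sigma_x\|^2\lesssim M$, rule (R2) bounds the right-hand side by $O(\sqrt{NM})$. We then write $\sigma=s+\hat\sigma$ and apply Proposition~\ref{prop:quad} to the part containing $\hat\sigma$. This gives
\begin{equation}\label{eq:J0}
[J+J_0]\lesssim N^{7/8},\qquad J_0:=\sum_{x,y}K(x+1-y)\,s_xp_y .
\end{equation}

\smallskip\noindent{\sl Step 2. The acoustic current $J_0$.}
Let
\[
G:=\sum_{x,y=1}^Nm(x,y)\Big(p_xp_y+\frac{s_xs_y}a\Big),\qquad m(x,y):=\frac{x+y}2\,K(x-y).
\]
The kernel $m$ is symmetric, and $m(x+1,y)-m(x,y-1)=K(x+1-y)$. By \eqref{eq:cons} and summation by parts,
\begin{align*}
\tfrac12AG={}&-J_0-\sum_{x,y}\big(m(x+1,y)-m(x,y)\big)\hat\sigma_xp_y
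+\frac ba\sum_{x,y}\big(m(x,y+1)-m(x,y)\big)s_xj_y\\
&+p_N\sum_xm(x,N)s_x-p_1\sum_xm(x,0)s_x .
\end{align*}
The kernels of the two double sums are $N/M$ times admissible kernels. These sums therefore contribute $O(N^{1/4}N^{5/8})=O(N^{7/8})$. The last two terms belong to $\Ran D_N$ and $\Ran D_0$, and their norms are $O(N/\sqrt M)$.

The argument used for $\EE(F)$ gives $\EE(G)\lesssim N^3/M^3+N^2/M\lesssim N^{5/4}$. We have $\la J,G\ra=0$ by parity, and $\la\delta,G\ra=0$ by (O1). By (R3), $[AG]\lesssim N^{5/8}$. Hence $[J_0]\lesssim N^{7/8}$.

\smallskip\noindent{\sl Step 3. Conclusion.}
By \eqref{eq:J0} and $[\delta]\lesssim1$, we obtain $[J^-]\lesssim N^{7/8}$. Therefore
\[
\DD(w)=\la w,J^-\ra\lesssim N^{7/8}\big(\gamma^{-1/2}\DD(w)^{1/2}+N^{1/2}\big),
\]
which gives $\DD(w)\lesssim\gamma^{-1}N^{7/4}$. Lemma~\ref{lem:response} completes the proof of Theorem~\ref{theo:main}. \qed

\section{Langevin thermostats}\label{sec:langevin}

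In this section, $Q_x^T-1$ is replaced in \eqref{eq:gen} by $T\partial_{p_x}^2-p_x\partial_{p_x}$. Let $\VV$ be the Hilbert space of functions $f\in L^2(\mu)$ with $\partial_{p_1}f,\partial_{p_N}f\in L^2(\mu)$. By a stationary state we now mean a probability density $f\in\VV$ that solves the stationary Fokker--Planck equation, that is, $\la f,L_\eps\phi\ra=0$ for all $\phi\in C_c^\infty$.

\begin{theo}
With these definitions, Theorems~\ref{theo:hypo} and~\ref{theo:main} hold for Langevin thermostats.
\end{theo}

\begin{proof}
We use cutoffs $\vartheta_R:=\vartheta(H/R)$, where $\vartheta$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. They are preserved by the flow and by the exchanges, and $|\partial_{p_x}\vartheta_R|^2\lesssim_N1/R$ for large $R$.

\smallskip\noindent{\sl Step 1. The domain.}
Omit the exchanges for a moment, since they form a bounded dissipative perturbation. Let $f\in L^2(\mu)$ solve $(1-L^*)f=0$ in the sense of distributions. By Friedrichs' commutator lemma, its mollifications $f_n$ satisfy $(1-L^*)f_n\to0$ in $L^2_{\rm loc}$. Testing against $\vartheta_R^2f_n$ and letting $n\to\infty$, we find
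\[
\|\vartheta_Rf\|^2\le\Gamma\sum_{x\in\{1,N\}}\|f\,\partial_{p_x}\vartheta_R\|^2 .
\]
Letting $R\to\infty$ gives $f=0$. The same argument applies to $L$. Hence the closures of $L$ and $L^*$ on $C_c^\infty$ are maximal dissipative and adjoint to each other. Using the cutoffs, one sees that their domains contain the constants and the function $X$ of Lemma~\ref{lem:response}.

\smallskip\noindent{\sl Step 2. Equilibrium estimates.}
In the definition of $\EE$, replace $\|D_0f\|^2+\|D_Nf\|^2$ by $\|\partial_{p_1}f\|^2+\|\partial_{p_N}f\|^2$. Then $\gamma\EE\lesssim\DD\lesssim\EE$ still holds. By the Gaussian Poincar\'e inequality, the new form dominates the old one. The two forms are equivalent on polynomials of bounded degree in the momenta, and all our test functions $B$ are of this kind. For such $B$, identity \eqref{eq:weak} extends from $f\in C_c^\infty$ to $f\in\Dom(L^*)$. Proposition~\ref{prop:local}, the bound on $L^{-1}$ and the rules (R1)--(R4) therefore remain valid.

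The corrector in the proof of Proposition~\ref{prop:local} satisfies $\|B\|_\VV\lesssim_N\|\HH u\|$. That proof thus also gives
\[
\|f-\la f\ra\|_\VV\le C(N,\gamma)\,\|L^*f\|_{\VV'} .
\]
Consequently $(L^*)^{-1}$ extends to a bounded map from the centred elements of $\VV'$ into $\VV$. It yields the unique centred weak solution, because $L\,C_c^\infty$ is dense in $L^2_0$.

\smallskip\noindent{\sl Step 3. The steady state.}
We have $L^*_\eps=L^*+\eps R'$, where
\[
R':=\tfrac\Gamma2\big((p_1-\partial_{p_1})^2-(p_N-\partial_{p_N})^2\big)
\]
is bounded from $\VV$ to the centred elements of $\VV'$. For small $\eps$, a Neumann series gives a unique weak solution $f_\eps\in\VV$ of mean $1$. It satisfies \eqref{eq:h} with $\Gamma/2$ in place of $\Gamma/4$.

Mollifying as in Step~1 and using the convexity of the absolute value, we obtain Kato's inequality: $\la|f_\eps|,L_\eps\phi\ra\ge0$ for all nonnegative $\phi\in C_c^\infty$. The nonnegative measure defined in this way has zero mass, because $|L_\eps\vartheta_R|\lesssim(1+p_1^2+p_N^2)/R$. Hence $|f_\eps|\in\VV$ is also a weak solution, and $f_\eps\ge0$ by uniqueness.

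The same change from $\Gamma/4$ to $\Gamma/2$ occurs in the formula for $SX$. Lemma~\ref{lem:response} is therefore unchanged, and the rest of Section~\ref{sec:main} applies as it stands.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} {\sc Bakry, D., Gentil, I., and Ledoux, M.}
{\em Analysis and geometry of Markov diffusion operators}. Springer, 2014.

\bibitem{BBO} {\sc Basile, G., Bernardin, C., and Olla, S.}
Thermal conductivity for a momentum conservative model. {\em Comm. Math. Phys. 287} (2009), 67--98.

\bibitem{BDLLOP} {\sc Basile, G., Delfini, L., Lepri, S., Livi, R., Olla, S., and Politi, A.}
Anomalous transport and relaxation in classical one-dimensional models. {\em Eur. Phys. J. Special Topics 151} (2007), 85--93.

\bibitem{BFLS} {\sc Bernard, E., Fathi, M., Levitt, A., and Stoltz, G.}
Hypocoercivity with Schur complements. {\em Ann. H. Lebesgue 5} (2022), 523--557.

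\bibitem{Bernardin} {\sc Bernardin, C.}
Superdiffusion of energy in Hamiltonian systems perturbed by a conservative noise. arXiv:1308.4330.

\bibitem{BG} {\sc Bernardin, C., and Gon\c calves, P.}
Anomalous fluctuations for a perturbed Hamiltonian system with exponential interactions. {\em Comm. Math. Phys. 325} (2014), 291--332.

\bibitem{BCMT} {\sc Bernou, A., Carrapatoso, K., Mischler, S., and Tristani, I.}
Hypocoercivity for kinetic linear equations in bounded domains with general Maxwell boundary condition. {\em Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 40} (2023), 287--338.

\bibitem{BLR} {\sc Bonetto, F., Lebowitz, J.~L., and Rey-Bellet, L.}
Fourier's law: a challenge to theorists. In {\em Mathematical physics 2000}, Imperial College Press, 2000, 128--150.

\bibitem{DMS} {\sc Dolbeault, J., Mouhot, C., and Schmeiser, C.}
Hypocoercivity for linear kinetic equations conserving mass. {\em Trans. Amer. Math. Soc. 367} (2015), 3807--3828.

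\bibitem{Doyon} {\sc Doyon, B.}
Diffusion and superdiffusion from hydrodynamic projections. {\em J. Stat. Phys. 186} (2022), Paper No.~25.

\bibitem{GJ} {\sc Gon\c calves, P., and Jara, M.}
Nonlinear fluctuations of weakly asymmetric interacting particle systems. {\em Arch. Ration. Mech. Anal. 212} (2014), 597--644.

\bibitem{Guo} {\sc Guo, Y.}
Decay and continuity of the Boltzmann equation in bounded domains. {\em Arch. Ration. Mech. Anal. 197} (2010), 713--809.

\bibitem{ILOS} {\sc Iacobucci, A., Legoll, F., Olla, S., and Stoltz, G.}
Thermal conductivity of the Toda lattice with conservative noise. {\em J. Stat. Phys. 140} (2010), 336--348.

\bibitem{JKO} {\sc Jara, M., Komorowski, T., and Olla, S.}
Superdiffusion of energy in a chain of harmonic oscillators with noise. {\em Comm. Math. Phys. 339} (2015), 407--453.

\bibitem{LQSY} {\sc Landim, C., Quastel, J., Salmhofer, M., and Yau, H.-T.}
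Superdiffusivity of asymmetric exclusion process in dimensions one and two. {\em Comm. Math. Phys. 244} (2004), 455--481.

\bibitem{LLP} {\sc Lepri, S., Livi, R., and Politi, A.}
Thermal conduction in classical low-dimensional lattices. {\em Phys. Rep. 377} (2003), 1--80.

\bibitem{LLP26} {\sc Lepri, S., Livi, R., and Politi, A.}
Anomalous transport in the Fermi--Pasta--Ulam--Tsingou model: a review and open problems. arXiv:2602.15512.

\bibitem{LMP} {\sc Lepri, S., Mej\'ia-Monasterio, C., and Politi, A.}
A stochastic model of anomalous heat transport: analytical solution of the steady state. {\em J. Phys. A 42} (2009), 025001.

\bibitem{Spohn} {\sc Spohn, H.}
Nonlinear fluctuating hydrodynamics for anharmonic chains. {\em J. Stat. Phys. 154} (2014), 1191--1227.

\bibitem{vB} {\sc van Beijeren, H.}
Exact results for anomalous transport in one-dimensional Hamiltonian systems. {\em Phys. Rev. Lett. 108} (2012), 180601.

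\end{thebibliography}
\end{document}
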